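\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\barM}{\overline{\mathcal{M}}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\stratum}{\PP\Omega^k\mathcal{M}_g(\mu)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
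\newtheorem{exa}[thm]{Example}

\begin{document}
\title[Complete families of Jacobians in strata]
{Complete families of Jacobians in strata of $k$-differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is not known whether a projectivized stratum of holomorphic differentials over $\CC$ can contain a complete curve. We study the version of this problem in which only the Jacobians are required not to degenerate. For every $k$, and for signatures with few entries or few distinct entries, we construct complete families of curves of compact type whose general member lies in the stratum and has prescribed spin parity. Their number of moduli is linear in the genus $g$ when the orders of the zeros are bounded, which is the largest possible order of growth. It is at least a constant times $g/(\log g)^2$ when the number of zeros is bounded.
\end{abstract}

\maketitle
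\tableofcontents

\section{Introduction}

We work over $\CC$. Fix integers $k\geq1$ and $g\geq2$, and a tuple $\mu=(m_1,\ldots,m_n)$ of integers with sum $k(2g-2)$. A $k$-differential of type $\mu$ on a smooth curve $X$ of genus $g$ is a meromorphic section $\xi$ of $K_X^k$ whose divisor is $\sum m_iz_i$, for distinct points $z_i$. It is \emph{primitive} if it is not a power of a $k'$-differential with $k'<k$. Since the points $z_i$ determine $\xi$ up to scale, we regard the projectivized stratum $\stratum$ as a subvariety of $\calM_{g,n}$. We call $\mu$ \emph{holomorphic} if all $m_i$ are positive.

Bainbridge, Chen, Gendron, Grushevsky and M\"oller \cite{BCGGM} determined the closure of $\stratum$ in $\barM_{g,n}$, and so all the ways in which a $k$-differential can degenerate. It is much less clear which degenerations an algebraic family can avoid. Unprojectivized strata of abelian differentials contain no complete curves \cite{Gen}, and neither do projectivized strata with a pole of order at least $k$ \cite{Chen}. For projectivized strata of holomorphic abelian differentials the existence of complete curves is an open problem, see \cite[Section~6.2]{CY}. Mullane \cite{Mul} has recently excluded them for $g\leq5$.

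In this paper we allow the curve to acquire separating nodes, so that its Jacobian remains an abelian variety. Let $\calM_{g,n}^{\ct}\subset\barM_{g,n}$ be the locus of curves of compact type. It maps to the moduli space $\calA_g$ of principally polarized abelian varieties.

\begin{df}
Let $\calC$ be a connected component of $\stratum$. A \emph{complete family of Jacobians in $\calC$} is an irreducible complete subvariety $Z\subset\calM_{g,n}^{\ct}$ whose general point lies in $\calC$. Its \emph{number of moduli} is the dimension of its image in $\calA_g$. We denote by $\delta(\calC)$ the largest number of moduli of such a family.
\end{df}

By Keel and Sadun \cite{KS}, for $g\geq3$ a complete subvariety of $\calM_g^{\ct}$ has dimension at most $2g-4$. Hence
\begin{equation}\label{eq:upper}
\delta(\calC)\leq 2g-4.
\end{equation}
Complete subvarieties of $\calM_g^{\ct}$ of dimension linear in $g$ can be obtained by gluing curves of small genus (see \cite{GMST}), but these contain no smooth curve. For families whose general member is smooth, the published constructions known to us give much less, even with no condition on differentials. The Satake compactification gives surfaces, and Kodaira's iterated covers give dimension of order $\log g$ (see \cite[Chapter~2]{HMo}). The plane curves $u^p=f(x)$, with $p$ prime and $\deg f=p$, give dimension about $\sqrt{2g}$. Inside strata, the best known examples are the two Shimura--Teichm\"uller curves in genus three and four \cite{Moe}.

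Our main result is that linear or almost linear growth occurs inside strata, including the minimal ones. We say that $\mu$ is of \emph{spin type} if $k$ is odd and all $m_i$ are even. In that case
\[
\theta_\xi=\calO_X\bigl(\tfrac12\dv\xi\bigr)\otimes K_X^{-(k-1)/2}
\]
is a theta characteristic. We call $h^0(X,\theta_\xi)$ mod $2$ the \emph{parity} of $\xi$. It is constant on each component of the stratum \cite{Ati,Mum}.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Suppose that no entry of $\mu$ equals $-k$ or $-2k$. Let $s$ be the number of distinct entries of $\mu$, and let $M=2k+\max_i|m_i|$. If
\begin{equation}\label{eq:range}
g\;\geq\; C\,\min(n^2,s^3)\,(\log M)^2,
\end{equation}
then $\stratum$ has a primitive non-hyperelliptic component $\calC$ with
\begin{equation}\label{eq:lower}
\delta(\calC)\;\geq\;\frac{g}{C\,s^2(\log M)^2}.
\end{equation}
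If $\mu$ is of spin type, there is such a component of each parity.
\end{thm}

The classification of components turns this into a statement about all of them.

\begin{cor}\label{cor:components}
Let $\mu$ be holomorphic. If $k=3$, assume that the stratum is not one of the exceptions listed in \cite{AA}. If \eqref{eq:range} holds, then \eqref{eq:lower} holds for every primitive non-hyperelliptic component $\calC$. In particular, given $k$ and $B$ there is $c>0$ such that, for all large $g$ and all such $\calC$:
\begin{itemize}
\item[(i)] if every $m_i$ is at most $B$, then $c\,g\leq\delta(\calC)\leq2g-4$;
\item[(ii)] if $n\leq B$, then $c\,g/(\log g)^2\leq\delta(\calC)\leq2g-4$.
\end{itemize}
\end{cor}

Thus the closure in $\calA_g$ of the image of such a component is far from being affine. There is also a consequence for flat geometry. Every translation surface contains a cylinder \cite{Mas}, so the moduli of cylinders are unbounded on every $\mathrm{GL}_2^+(\RR)$-orbit. Algebraic subvarieties can behave in the opposite way.

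\begin{cor}\label{cor:cylinders}
Let $k=1$, and let $\mu$ be holomorphic and satisfy \eqref{eq:range}. Every non-hyperelliptic component of the stratum contains a closed algebraic subvariety of dimension at least $g/(Cs^2(\log M)^2)$ on which the moduli of all flat cylinders are uniformly bounded.
\end{cor}

Theorem~\ref{thm:main} follows from an effective statement. Let $p$ be an odd prime. For $m\in\ZZ$, let $b_m\in\{0,\ldots,p-1\}$ be the number of entries of $\mu$ equal to $m$, reduced modulo $p$, and put $b=\sum_m b_m$. We call $p$ \emph{admissible} for $\mu$ if $p\nmid k$, and $p\nmid(m+k)(m+2k)$ whenever $b_m\neq0$.

\begin{thm}\label{thm:effective}
Let $p$ be admissible for $\mu$, and let $d\geq1$ be an integer with
\begin{equation}\label{eq:effective}
2pd+b+5\;\leq\;\frac{2g-2}{p-1}.
\end{equation}
Then some component of $\stratum$ has a complete family of Jacobians with $d$ moduli whose general member is a primitive $k$-differential on a non-hyperelliptic curve. If $\mu$ is of spin type, the parity can be prescribed.
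\end{thm}

These results fall short of a full answer in two ways. Our families contain singular curves, so the problem of complete curves in the strata themselves remains open. Moreover, the method does not reach signatures with many distinct entries, see Example~\ref{ex:limit}.

Our curves are cyclic covers of degree $p$ of a fixed curve. Such a cover can acquire a non-separating node only when branch points whose exponents add up to zero modulo $p$ come together. This criterion is well known. It underlies the cocompactness condition of Deligne and Mostow \cite{DM} and the use of cluster pictures in \cite{DDMM}. If the branch points move in a general linear system, it allows fewer than $p$ parameters. We move them instead as the roots of a polynomial $f$ \emph{whose derivative is a $p$-th power}. Arbitrarily many roots may then collide, but their number is always $1$ modulo $p$, and about $(\deg f)/p$ parameters remain. The Jacobian of the fixed curve gives enough freedom to obtain the type $\mu$ and the required component.

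The paper is organized as follows. In Section~\ref{sec:covers} we construct the complete families of covers. In Section~\ref{sec:differentials} we equip them with $k$-differentials and compute the discrete invariants. In Section~\ref{sec:dimension} we prove the results stated above, and Section~\ref{sec:examples} contains examples.

\section{Cyclic covers of compact type}\label{sec:covers}

Throughout this section $p$ is an odd prime and $Y$ is a hyperelliptic curve of genus $h\geq2$. We fix a double cover $x\colon Y\to\PP^1$ that is unramified over $\infty$, and write $H=x^{-1}(\infty)$. We also fix an integer $a$ prime to $p$ and a non-zero rational function $\varphi$ on $Y$ such that, modulo $p$,
\begin{itemize}
\item[(a)] $\ord_y\varphi\equiv0$ at every Weierstrass point $y$;
\item[(b)] $\ord_y\varphi\equiv2a$ at both points $y\in H$;
\item[(c)] $\ord_y\varphi\not\equiv-a$ at every other point $y$.
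\end{itemize}
Let $S\subset\CC$ be a finite set containing the finite values of $x$ at the Weierstrass points and at the points where $p\nmid\ord_y\varphi$.

Fix $r\geq0$. For a monic polynomial $q$ of degree $r$ and $c\in\CC$, put
\begin{equation}\label{eq:f}
f(x)=c+\int_0^x q(x')^p\,dx'.
\end{equation}
This polynomial has degree $pr+1$. Let $U\subset\CC^{r+1}$ be the set of pairs $(q,c)$ for which the roots of $f$ are simple and lie outside $S$. It is Zariski open, and it is non-empty because for each $q$ only finitely many $c$ are excluded. For $(q,c)\in U$, let $\pi\colon X_f\to Y$ be the smooth cyclic cover given by
\begin{equation}\label{eq:cover}
u^p=\varphi\cdot f(x)^a .
\end{equation}
The \emph{exponent} of a point of $Y$ is the order of the right hand side at that point, modulo $p$. The branch points are the points of non-zero exponent. The points over the roots of $f$ have exponent $a$. So do the two points of $H$, since $2a-(pr+1)a\equiv a$. The remaining branch points do not depend on $f$. As the branch points stay distinct over $U$, the curves $X_f$ form a smooth family of connected curves. Let $g$ be their genus.

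\begin{prop}\label{prop:complete}
The moduli map $U\to\calM_g$ has finite fibers, and the closure of its image in $\barM_g$ is contained in $\calM_g^{\ct}$.
\end{prop}

\subsection{Roots in discs}

Let $\KK$ be the field of convergent Puiseux series in $t$, with valuation $\val$. It is algebraically closed, with residue field $\CC$. A \emph{disc} is a set of the form $\{z\in\KK:\val(z-z_0)\geq\rho\}$ with $\rho\in\QQ$. An \emph{open disc} is defined by the strict inequality. The next lemma is an instance of the classical non-archimedean Rolle theorem.

\begin{lm}\label{lm:rolle}
Let $f\in\KK[x]$ satisfy $f'=q^p$ with $0\neq q\in\KK[x]$. If a disc or an open disc contains $j\geq1$ roots of $f$, counted with multiplicity, then $j\equiv1\pmod p$.
\end{lm}

\begin{proof}
An open disc contains the same roots of $f$ as some disc, so it suffices to treat discs. After an affine substitution, the disc is $\{\val\geq0\}$. Call a polynomial normalized if the least valuation of its coefficients is zero. Factoring into linear terms shows that the number of roots of a normalized polynomial in this disc is the degree of its reduction in $\CC[x]$.

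Multiply $f$ by a constant so that it is normalized. Its reduction has degree $j\geq1$. In characteristic zero the derivative of this reduction is non-zero of degree $j-1$. Hence $f'$ is normalized and has exactly $j-1$ roots in the disc. Every root of $f'$ has multiplicity divisible by $p$, so $p\mid j-1$.
\end{proof}

\subsection{Clusters of branch points}

Consider a family of connected cyclic covers of $Y$ of degree $p$ over a punctured neighborhood of a point $t=0$ of a smooth algebraic curve. After a base change, the branch points are holomorphic functions $y(t)\in Y$ that extend over $t=0$. Let $y_0\in Y$, and let $\sigma$ be a local coordinate centered at $y_0$. Each branch point $y$ with $y(0)=y_0$ gives an element $\sigma(y)\in\KK$ of positive valuation.

A \emph{cluster at $y_0$} is a set of at least two branch points of the form
\[
I=\{y:\ y(0)=y_0,\ \sigma(y)\in\Delta\},
\]
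where $\Delta\subset\{\val>0\}$ is a disc. Its \emph{weight} is the sum of the exponents of its points. Clusters do not depend on $\sigma$, because a change of coordinate preserves the valuations of differences.

\begin{lm}\label{lm:criterion}
If every cluster has non-zero weight in $\ZZ/p$, then the stable limit of the covering curves is of compact type.
\end{lm}

\begin{proof}
Let $Y_0$ be the stable limit of $Y$ marked by the branch points. It consists of $Y$ with trees of rational curves attached. A rational component lying over $y_0$ has a coordinate of the form $(\sigma-\sigma(y_1))/t^\rho$ with $\rho>0$, in which the node leading towards $Y$ is at infinity. Therefore the branch points that a node separates from $Y$ form a cluster.

After a further base change, the covers converge to an admissible $\ZZ/p$-cover $X_0\to Y_0$, see \cite[Section~4]{HMu} and \cite{ACV}. The vanishing cycle of a node of $Y_0$ bounds a topological disc containing exactly the branch points of the corresponding cluster. The monodromy along this cycle is the weight of the cluster, which generates $\ZZ/p$. Hence $X_0\to Y_0$ is totally ramified over every node. It follows that every node and every component of $Y_0$ has a single preimage. So the dual graph of $X_0$ is that of $Y_0$, which is a tree, and it remains a tree after stabilization.
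\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
A curve $X$ of genus $g$ has finitely many subgroups $G\subset\Aut(X)$ of order $p$. For each of them there are finitely many isomorphisms $X/G\cong Y$, since $h\geq2$. Thus $X_f$ determines the branch locus in $Y$ up to finitely many choices. The branch locus determines the roots of $f$, and hence $(q,c)$, because $q$ is monic. This proves the first claim.

Every point in the closure of the image is a limit along an algebraic curve in $U$. So we may assume that $q$ and $c$ have coefficients in $\KK$, and it suffices to check the hypothesis of Lemma~\ref{lm:criterion}. Let $I$ be a cluster at $y_0$, given by $\Delta=\{\val(\sigma-\sigma_1)\geq\rho\}$, and put $x_0=x(y_0)$. All congruences below are modulo $p$.

\smallskip
\emph{Case 1: $y_0$ is neither a Weierstrass point nor in $H$.} Take $\sigma=x-x_0$. Then $I$ consists of $j$ points corresponding to the roots of $f$ in a disc, and possibly the constant point $y_0$. Since $|I|\geq2$ we have $j\geq1$, so $j\equiv1$ by Lemma~\ref{lm:rolle}. The weight is $a$ or $a+\ord_{y_0}\varphi$, and it is non-zero by (c).

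\smallskip
\emph{Case 2: $y_0$ is a Weierstrass point.} Choose $\sigma$ with $x-x_0=\sigma^2$. By (a), the point $y_0$ is not a branch point. If $0\in\Delta$, then $\Delta$ is the preimage of the disc $\{\val(x-x_0)\geq2\rho\}$. Each root of $f$ in this disc gives two points of $I$, so the weight is $2a$ by Lemma~\ref{lm:rolle}. If $0\notin\Delta$, then $\rho>\val\sigma_1$, and $x$ maps $\Delta$ bijectively onto the disc
\[
\{\val(x-x_0-\sigma_1^2)\geq\rho+\val\sigma_1\}.
\]
The weight is then $a$.

\smallskip
\emph{Case 3: $y_0\in H$.} Take $\sigma=1/x$. If $0\notin\Delta$, then $x$ maps $\Delta$ bijectively onto the disc $\{\val(x-1/\sigma_1)\geq\rho-2\val\sigma_1\}$, and the weight is $a$. If $0\in\Delta$, then $I$ consists of $y_0$ and one point for each root of $f$ outside the open disc $\{\val x>-\rho\}$. The number $j$ of roots inside this open disc satisfies $j=0$ or $j\equiv1$. Thus $|I|=pr+2-j$ is congruent to $2$ or $1$, and the weight is $2a$ or $a$.

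\smallskip
Since $p$ is odd and $p\nmid a$, the weight is non-zero in all cases.
\end{proof}

\section{$k$-differentials on the covers}\label{sec:differentials}

In this section we fix $\mu$, $p$ and $d$ as in Theorem~\ref{thm:effective}, and we put $r=d-1$. We first construct a family of $pk$-differentials on a fixed curve $Y$. Their $p$-th roots live on covers of the form \eqref{eq:cover}, which are intermediate covers of the canonical covers of \cite[Section~2.1]{BCGGM}.

\begin{prop}\label{prop:differentials}
The data of Section~\ref{sec:covers} can be chosen so that the curves $X_f$ are non-hyperelliptic of genus $g$ and carry primitive $k$-differentials $\xi_f$ of type $\mu$, depending algebraically on $(q,c)\in U$. If $\mu$ is of spin type, the parity of $\xi_f$ can be prescribed.
\end{prop}

The proof takes up the rest of the section.

\subsection{The base curve}

Choose $h$ with $2\leq h\leq(p+1)/2$ and $h\equiv g$ modulo $(p-1)/2$. Then
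\begin{equation}\label{eq:N}
N=\frac{2g-2-p(2h-2)}{p-1}
\end{equation}
is an integer, and $N\geq(2g-2)/(p-1)-p$. Put $w=N-b-2(pr+2)$. By \eqref{eq:effective},
\begin{equation}\label{eq:w}
w\;\geq\;(2pd+b+5-p)-b-(2pd-2p+4)\;=\;p+1\;\geq\;2h .
\end{equation}
Take $Y$, $x$ and $H$ as in Section~\ref{sec:covers}, with $Y$ of genus $h$, and put
\[
a=-k(p-1)\equiv k\pmod p.
\]

Divide the entries of $\mu$ into groups of $p$ equal entries and $b$ single entries, where $b_m$ of the single entries are equal to $m$. Choose distinct points of $Y$, one for each group and one for each single entry, away from $H$ and from the Weierstrass points. Let $D$ be the divisor with coefficient $pm$ at the point of a group of entries $m$, and with coefficient $m+a$ at the point of a single entry $m$. For a divisor $W$ of degree $w$, put
\[
E=D+a\bigl(W+(pr+2)H\bigr).
\]
By \eqref{eq:N} we have $\deg E=k(2g-2)+aN=pk(2h-2)$.

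We now choose $W$. Let $e=\gcd(k,m_1,\ldots,m_n)$. Put $\epsilon=2$ if $\mu$ is of spin type, and $\epsilon=1$ otherwise. Then $\epsilon e$ divides $a$ and all coefficients of $D$, and $\gcd(p\epsilon,e)=1$. Fix a point $\tau\in\Pic^0(Y)$ of order exactly $e$. In the spin case, fix also a theta characteristic $\vartheta$ on $Y$. We require
\begin{equation}\label{eq:class}
\frac{E}{e}\sim\frac{pk}{e}K_Y+\tau\quad\text{if }\epsilon=1,
\qquad\qquad
\frac{E}{2e}\sim\frac{pk}{e}\,\vartheta+\tau\quad\text{if }\epsilon=2 .
\end{equation}
In each case the two sides have the same degree, and $W$ enters with the non-zero integer coefficient $a/(\epsilon e)$. Since $\Pic^0(Y)$ is divisible, some class $[W]\in\Pic^w(Y)$ solves \eqref{eq:class}. By \eqref{eq:w} this class has no base points. We can therefore take $W$ effective, reduced, and disjoint from $H$, from the Weierstrass points and from the points already chosen.

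\subsection{The differentials}

In both cases \eqref{eq:class} gives $E\sim pkK_Y$. Let $\eta$ be a $pk$-differential on $Y$ with divisor $E$. Let $\alpha$ be any non-zero meromorphic one-form on $Y$, and put $\varphi=\eta/\alpha^{pk}$.

Modulo $p$, the orders of $\varphi$ are the coefficients of $E$. They are $2k$ on $H$, $k$ on $W$, $m+k$ at the point of a single entry $m$, and zero elsewhere. So (a) and (b) hold, and (c) holds because $p$ divides none of $k$, $2k$ and $m+2k$. Let $S$ be the set of values of $x$ at the Weierstrass points, at the chosen points and on $W$. This fixes all the data of Section~\ref{sec:covers}.

For $(q,c)\in U$, the $pk$-differential $\eta_f=\eta\cdot f(x)^a$ has divisor
\[
E_f=D+a\bigl(W+H+x^{-1}\{f=0\}\bigr).
\]
On the cover \eqref{eq:cover} we define the $k$-differential
\[
\xi_f=u\cdot\pi^*\alpha^k,\qquad\text{so that}\qquad \xi_f^{\,p}=\pi^*\eta_f .
\]
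Since $p\nmid m+k$ for each single entry $m$, the cover has $b+w+2(pr+2)=N$ branch points. By \eqref{eq:N} and the Riemann--Hurwitz formula, $X_f$ has genus $g$. Let $R$ be the reduced ramification divisor on $X_f$. Then
\begin{equation}\label{eq:div}
p\cdot\dv\xi_f=\pi^*E_f+pk(p-1)R=\pi^*E_f-paR .
\end{equation}
So $\xi_f$ has order $m$ at the point above a single entry $m$, order $m$ at each of the $p$ points above a group of entries $m$, and order zero everywhere else. Hence it is of type $\mu$.

The deck transformation has odd order and $N>4$ fixed points. A non-trivial automorphism of odd order of a hyperelliptic curve acts non-trivially on the quotient $\PP^1$, so it has at most four fixed points. Thus $X_f$ is not hyperelliptic.

\subsection{Primitivity and parity}

Since $\epsilon e$ divides $a$, the equivalences \eqref{eq:class} also hold with $E_f$ in place of $E$. We write $X=X_f$ and $\xi=\xi_f$.

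\begin{lm}\label{lm:primitive}
The $k$-differential $\xi$ is primitive.
\end{lm}

\begin{proof}
Suppose that $\xi$ is the $l$-th power of a $(k/l)$-differential. Then $l\mid e$ and $\frac1l\dv\xi\sim\frac klK_X$. By \eqref{eq:class} we have $E_f/l\sim(pk/l)K_Y+(e/l)\epsilon\tau$. Dividing \eqref{eq:div} by $l$ and using $K_X\sim\pi^*K_Y+(p-1)R$, we obtain
\[
\frac{pk}{l}K_X\;\sim\;\frac{pk}{l}K_X+\pi^*\Bigl(\frac el\,\epsilon\tau\Bigr).
\]
Pushing forward to $Y$ gives $p\epsilon(e/l)\tau=0$. As $\tau$ has order $e$ and $\gcd(p\epsilon,e)=1$, it follows that $l=1$.
\end{proof}

\begin{lm}\label{lm:parity}
Let $\mu$ be of spin type. Then $h^0(X,\theta_\xi)-h^0(Y,\vartheta)$ mod $2$ depends only on $p$ and on the list of exponents of the branch points.
\end{lm}

\begin{proof}
The class $\theta'=\pi^*\vartheta+\frac{p-1}2R$ is a theta characteristic on $X$. By \eqref{eq:class} we have $E_f/2\sim pk\vartheta$, so \eqref{eq:div} gives $\frac p2\dv\xi\sim pk\theta'$. By definition $\frac12\dv\xi\sim\theta_\xi+(k-1)\theta'$. Hence $p(\theta_\xi-\theta')\sim0$. Also $2(\theta_\xi-\theta')\sim0$, and $p$ is odd, so $\theta_\xi\sim\theta'$.

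Decompose
\[
\pi_*\calO_X\bigl(\tfrac{p-1}2R\bigr)=\bigoplus_{j\in\ZZ/p}L_j
\]
into eigensheaves, where the local sections of $L_j$ are products of $u^j$ with functions on $Y$. These are line bundles, and $L_0=\calO_Y$. The relative dualizing sheaf of $\pi$ is $\calO_X((p-1)R)$, so the trace pairing makes the left hand side self-dual. Thus $L_{-j}\cong L_j^{-1}$. By Riemann--Roch and Serre duality,
\[
h^0(\vartheta\otimes L_j)-h^0(\vartheta\otimes L_{-j})=\deg L_j ,
\]
and therefore
\[
h^0(X,\theta')\;\equiv\; h^0(Y,\vartheta)+\sum_{j=1}^{(p-1)/2}\deg L_j\pmod 2 .
\]
Let $o_y$ be the order at $y$ of the function $u^p$ on $Y$. Since $\sum_y o_y=0$, we have
\[
\deg L_j=\sum_{y\in Y}\left(\left\lfloor\frac{jo_y+(p-1)/2}{p}\right\rfloor-\frac{jo_y}{p}\right).
\]
Each summand depends only on $o_y$ mod $p$, and it vanishes when $p\mid o_y$.
\end{proof}

The list of exponents does not depend on $\vartheta$, and $Y$ has both odd and even theta characteristics. By Lemma~\ref{lm:parity} both parities of $\xi$ occur. This completes the proof of Proposition~\ref{prop:differentials}. \qed

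\section{Dimension of complete families}\label{sec:dimension}

We now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
Take the family of Proposition~\ref{prop:differentials}. Its base $U$ has dimension $r+1=d$. Over a connected finite \'etale cover $U'\to U$ we can label the $p$ points above each group, which gives a morphism $U'\to\stratum$. Let $Z$ be the closure of its image in $\barM_{g,n}$. It is irreducible and complete.

Forgetting marked points and stabilizing does not change the first Betti number of the dual graph. So Proposition~\ref{prop:complete} shows that $Z\subset\calM_{g,n}^{\ct}$. By the same proposition and the Torelli theorem, the image of $Z$ in $\calA_g$ has dimension $d$. The remaining claims are part of Proposition~\ref{prop:differentials}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $g\geq2$, some $m_i$ is positive, so $M\geq3$. Put
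\[
P=2k\prod_m\bigl|(m+k)(m+2k)\bigr|,
\]
where $m$ runs over the distinct entries of $\mu$. Then $2\leq P\leq M^{3s}$. The least prime $p$ not dividing $P$ is odd and admissible. The product of all primes below $p$ divides $P$, so Chebyshev's estimate gives
\[
p\leq C_1\,s\log M
\]
for an absolute constant $C_1\geq1$.

Put $T=\min(n^2,s^3)(\log M)^2$. We have $s\leq n$ and $b\leq\min(n,sp)$. It follows that $p^2\leq C_1^2T$ and $bp\leq C_1^2T$, and also $5p\leq2p^2$. Take $C=5C_1^2$. Then \eqref{eq:range} gives $2p^2\leq g$ and $(b+5)p\leq g$. The integer $d=\lfloor g/(2p^2)\rfloor$ is therefore positive, and
\[
2pd+b+5\;\leq\;\frac{2g}{p}\;\leq\;\frac{2g-2}{p-1},
\]
where the last step uses $g\geq p$. Theorem~\ref{thm:effective} now applies, and
\[
d\;\geq\;\frac{g}{4p^2}\;\geq\;\frac{g}{Cs^2(\log M)^2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:components}]
With the above choice of $C$, inequality \eqref{eq:range} implies $g\geq5$. We use the following classification. For $g\geq5$ and holomorphic $\mu$, the stratum with unlabeled zeros has two primitive non-hyperelliptic components if $\mu$ is of spin type, and one otherwise. This is due to Kontsevich and Zorich \cite{KZ} for $k=1$, to Lanneau \cite{Lan} for $k=2$, and to Apisa and Aygun \cite{AA} for $k\geq3$, apart from the cubic strata that we have excluded.

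Parity is constant on components, so Theorem~\ref{thm:main} reaches each of these components. Relabeling zeros of equal order preserves $\delta$, and it permutes transitively the labeled components above a given unlabeled one. This proves the first claim. In case (i) we have $s\leq B$ and $M\leq2k+B$. In case (ii) we have $s\leq n\leq B$ and $M\leq2kg$. In both cases \eqref{eq:range} holds for large $g$, and the bounds follow from \eqref{eq:lower} and \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cylinders}]
Let $Z$ be a complete family of Jacobians in the component $\calC$, as given by Corollary~\ref{cor:components}. Then $Z\cap\calC$ is closed in $\calC$ and has at least the stated dimension. Suppose that it contains a sequence of surfaces with cylinders whose moduli tend to infinity. The core curves have non-zero periods, so they are non-separating, and their hyperbolic lengths tend to zero. A limit point of the sequence in $Z$ then has a non-separating node, which contradicts $Z\subset\calM_{g,n}^{\ct}$.
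\end{proof}

\section{Examples}\label{sec:examples}

\begin{exa}[Minimal and principal strata]
Let $k=1$ and $\mu=(2g-2)$. An odd prime is admissible if and only if it divides neither $g$ nor $2g-1$. For $g\equiv1\pmod3$ we can take $p=3$, with $b=1$. For such $g\geq13$, the odd and the even non-hyperelliptic components therefore both satisfy
\[
\delta(\calC)\geq\lfloor(g-7)/6\rfloor .
\]
For the principal stratum of abelian differentials, $p=5$ is always admissible, and gives $\delta(\calC)\geq\lfloor(g-19)/20\rfloor$. For the principal stratum of quadratic differentials, $p=7$ gives $\delta(\calC)\geq\lfloor(g-34)/42\rfloor$.
\end{exa}

\begin{exa}[Covers of the line]
In special genera the base curve can be replaced by $\PP^1$. Let $q$ be monic of degree $r\geq2$, and consider
\[
u^3=c+\int_0^xq(x')^3\,dx',\qquad \omega=\frac{dx}{u^2}.
\]
For general $(q,c)$ this curve is non-hyperelliptic of genus $g=3r$, and $\omega$ has a single zero, at infinity. In any degeneration of the marked line, the side of a node away from $\infty$ contains the roots lying in a disc. Their number is $1$ modulo $3$ by Lemma~\ref{lm:rolle}, so the proof of Lemma~\ref{lm:criterion} shows that all limits are of compact type. The affine group of the line acts on the $r+1$ parameters, and each curve comes from finitely many orbits. We obtain a complete family of Jacobians with $g/3-1$ moduli in a non-hyperelliptic component of the minimal stratum.
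\end{exa}

\begin{exa}[A signature that is not covered]\label{ex:limit}
Let $k=1$ and $\mu=(1,2,\ldots,s)$, where $s(s+1)/2=2g-2$. Every entry is single, so $b=s$, and an admissible prime must exceed $s+2$. Then $(2g-2)/(p-1)<s$, and \eqref{eq:effective} fails. We do not know whether $\delta(\calC)>0$ for these strata when $s$ is large.
\end{exa}

\end{document}
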